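\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\theoremstyle{remark}
\newtheorem{Rm}[Thm]{Remark}

\newcommand{\Z}{\mathbf Z}
\newcommand{\R}{\mathbf R}
\newcommand{\RP}{\mathbf{RP}}
\newcommand{\Qe}{\mathbf Q_8}
\newcommand{\Pin}{\mathrm{Pin}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}

\title{The Cappell--Shaneson $s$--cobordisms are not products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Cappell and Shaneson's $s$--cobordism $H$ from the quaternionic $3$--manifold $Q$ to itself is not smoothly a product, and that none of its three double covers is. Thus $H$ is an exotic $Q\times[0,1]$. Their $s$--cobordisms of the generalized quaternionic spaces are not products either. We also find infinitely many smooth structures on $S\times[0,1]$ and on $S\times S^1$ for every spherical $3$--manifold $S$ whose fundamental group has order divisible by $4$. The proofs use Miyazawa's real Seiberg--Witten degree.
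\end{abstract}

\maketitle

\setcounter{section}{-1}
\section{Introduction}

The quotient $Q=S^3/\Qe$ of the $3$--sphere by the quaternion group contains a Klein bottle $K$ whose complement is an open solid torus. A tubular neighborhood $N$ of $K$ in the interior of $Q\times[0,1]$ is a disk bundle. Cappell and Shaneson \cite{cs2} exchanged it for a punctured torus bundle $M$ with the same boundary, and obtained an $s$--cobordism
$$H=(Q\times[0,1]-\operatorname{int}N)\cup M .$$
For the generalized quaternion group of order $2^{r+2}$ the same recipe gives an $s$--cobordism $H_r$, with $H_1=H$. The question raised by their work is whether these cobordisms, or their covers, are smoothly products.

Akbulut \cite{a} studied $H$ by handlebody methods. His main theorem states that the $8$--fold cover of $H$ is $S^3\times[0,1]$, and he left the question open for $H$ itself. It is known that $H$ is \emph{homeomorphic} to $Q\times[0,1]$, by the classification in \cite{cs1}; see \cite[Remark 1.5]{c}. Chen \cite{c} proved that symplectic $s$--cobordisms of spherical $3$--manifolds, with their canonical contact structures, are products. He conjectured that a smooth one is a product whenever its universal cover is, which suggested that $H$ is standard. We show that it is exotic.

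\begin{Thm}\label{one}
$H$ is not diffeomorphic to $Q\times[0,1]$. None of its three connected double covers is diffeomorphic to $L(4,1)\times[0,1]$.
\end{Thm}

\begin{Thm}\label{two}
For every $r\ge1$, the $s$--cobordism $H_r$ is not diffeomorphic to a product.
\end{Thm}

Both theorems hold for every identification of the circle bundles $\partial M$ and $\partial N$. Their proof produces a closed $4$--manifold that can be used to change many other product cobordisms.

\begin{Thm}\label{three}
Let $S$ be a spherical $3$--manifold with $|\pi_1(S)|$ divisible by $4$. Then there are infinitely many pairwise non-diffeomorphic smooth manifolds homeomorphic to $S\times[0,1]$. The same is true for $S\times S^1$.
\end{Thm}

For instance $S$ can be $Q$, a lens space $L(4p,q)$, or the Poincar\'e sphere.

Our invariant is the degree of the real Seiberg--Witten map. Real Seiberg--Witten theory was developed in \cite{tw,n,ka,kmt}. Miyazawa \cite{m} introduced the degree, proved a gluing theorem for it, and computed it for twist-roll spun knots. He deduced that the exterior of the standard $\RP^2$ in $S^4$, which is bounded by $Q$, has infinitely many smooth structures. That is the closest earlier result, and the proof of Theorem~\ref{three} follows its pattern. The analysis we need is contained in \cite{m,f,bf}. We make no use of the recently announced exotic $4$--spheres discussed in \cite{x}.

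There are three steps. First, a double cover of $M$ turns out to be the complement of a torus in the manifold obtained by surgery on the $2$--twist spun $(-2,3,7)$ pretzel knot. This knot has degree $3$, which settles one double cover of $H$. Second, the $4$--fold cover of $M$ carries three involutions, and we prove a congruence modulo $8$ among their degrees. It passes the information to an involution whose degree we do not compute. Third, we cap off one end of the cobordism and find that this last degree is an obstruction for every $r$.

We do not decide whether the $4$--fold cover of $H$ is a product. Theorem~\ref{one} and Akbulut's theorem together contradict Chen's conjecture, but we do not claim that consequence as proved here; Remark~\ref{last} explains why.

\section{Construction of $H$ and its double covers}

Put $I=[0,1]$. View $K$ as a circle bundle over a circle, with fiber $x$ and section $t$, so that
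$$\pi_1(K)=\langle t,x\mid txt^{-1}=x^{-1}\rangle .$$
Let $o$ be the orientation line bundle of $K$. The boundary of its interval bundle is a torus with basis $t^2,x$. For $n\ge1$ let $Q(n)$ be the result of filling this torus along $t^2x^n$. Then $Q(n)=S^3/G$, where $G\subset SU(2)$ is the binary dihedral group of order $4n$. In particular $Q(1)=L(4,1)$ and $Q(2)=Q$.

The $x$--circles extend to a circle bundle $Q(n)\to\RP^2$, with $K$ lying over a projective line. Let $B(n)$ be the associated disk bundle. Its double cover is the disk bundle over $S^2$ of Euler number $\pm2n$, according to the orientation.

Every diffeomorphism of a spherical $3$--manifold is isotopic to an isometry \cite{mc}. We use two consequences.
\begin{itemize}
\item[(S1)] A spherical $3$--manifold has finite mapping class group, and all of its mapping tori have metrics of positive scalar curvature.
\item[(S2)] A diffeomorphism of $Q(n)$ that induces an inner automorphism of $G$ is isotopic to the identity.
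\end{itemize}
For (S2), note that such an isometry lifts to a map $v\mapsto pvq^{-1}$ with $p$ in the centralizer of $G$, and that this centralizer is $\{\pm1\}$ or a circle.

The tubular neighborhood $N$ of $K$ in $Q(n)\times I$ is the disk bundle of $o\oplus\R$. Its structure group is generated by one reflection. Let $T_0$ be the torus with an open disk removed. Consider the diffeomorphisms of $T_0$ that restrict on $\partial T_0$ to the identity or to that reflection, and let $\mathcal G$ be the group of their isotopy classes. The components of this diffeomorphism group are contractible \cite{es}. So a $T_0$--bundle over $K$, together with an isomorphism of its boundary with the circle bundle $\partial N$, is determined by a homomorphism $\pi_1(K)\to\mathcal G$.

The orientation preserving subgroup of $\mathcal G$ is the braid group $B_3=\langle\sigma_1,\sigma_2\rangle$. Its center is generated by $\Delta=(\sigma_1\sigma_2)^3$, which acts on $H_1(T_0)$ by $-\mathrm{Id}$. The boundary twist $\Delta^2$ generates the kernel of $\mathcal G\to GL(2,\Z)$. Conjugation by an orientation reversing element inverts $\Delta$ and changes the sign of the exponent sum. Let $a\in\mathcal G$ be any lift of $A$ or of $-A$, where
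$$A=\begin{pmatrix}0&1\\1&1\end{pmatrix}.$$
For $\ell\in\Z$ let $M(\ell)$ be the bundle with monodromy $t\mapsto a$, $x\mapsto\Delta^\ell$, and put
$$H(n,\ell)=(Q(n)\times I-\operatorname{int}N)\cup M(\ell).$$
We leave $a$ out of the notation, because our statements hold for every choice of it.

The Cappell--Shaneson bundle has monodromy $t\mapsto A$, $x\mapsto-\mathrm{Id}$ \cite[Section 2]{a}. Hence, however the boundary circle bundles are identified,
$$H_r=H(2^r,\ell)\quad\text{for some odd }\ell .$$

The braid $a^2$ commutes with $a$, so it has exponent sum $0$. Its matrix $A^2$ has trace $3$, and $\det(A^2-\mathrm{Id})=-1$. A $3$--braid is determined by its matrix and its exponent sum, and $SL(2,\Z)$ has one conjugacy class of trace $3$. So $a^2$ is conjugate to $\sigma_1\sigma_2^{-1}$, the monodromy of the figure eight knot.

Mapping the fibers $T_0$ to disks gives a map $H(n,\ell)\to Q(n)\times I$ which is the identity outside $M(\ell)$. We use it to pull back covers. For $n$ even, $Q(n)$ has three connected double covers. They correspond to the subgroups $\langle t^2,x\rangle$, $\langle t,x^2\rangle$ and $\langle tx,x^2\rangle$ of $\pi_1(K)$. In the first, $K$ lifts to a Heegaard torus of a lens space. In the other two it lifts to a Klein bottle. Since $(tx)^2=t^2$, we can read these two off from the definition.

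\begin{Lem}\label{covers}
For $n$ even, the double covers of $H(n,\ell)$ given by $\langle t,x^2\rangle$ and $\langle tx,x^2\rangle$ are the cobordisms $H(n/2,2\ell)$ built from $a$ and from $a\Delta^\ell$ respectively.\qed
\end{Lem}

\section{The real degree}

By a \emph{real manifold} we mean a connected oriented manifold with an orientation preserving involution $\iota$, a spin$^c$ structure, and an antilinear involution of the spinor bundle that covers $\iota$ and is compatible with Clifford multiplication. The fixed set of $\iota$ is empty or of codimension two. A superscript $-$ denotes the $(-1)$--eigenspace of $\iota^*$ on real cohomology.

We recall two standard facts \cite{n,ka,m}. If $\iota$ is free, two such real structures differ by an element of $H^2$ of the quotient, with coefficients in $\Z$ twisted by the double cover. If $\iota$ preserves a spin structure and its lifts have square $-1$, we call $\iota$ \emph{odd}; a lift composed with the quaternion $\mathbf j$ is then a real structure. A free involution that preserves a spin structure is odd exactly when the spin structure does not descend.

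Call a closed real $4$--manifold $V$ \emph{admissible} if
$$H^1(V)^-=0,\qquad H^+(V)^-=0,\qquad c_1^2=\sigma(V).$$
The Seiberg--Witten map, restricted to configurations fixed by the real structure, then has a finite dimensional approximation which is a map between spheres of the same dimension. Following \cite{m}, we write $\deg V$ for the absolute value of its degree. It has two basic properties.
\begin{itemize}
\item[(D1)] $\deg V$ is odd. Indeed the map commutes with the gauge transformation $-1$, and on the fixed set of $-1$ it is a linear isomorphism.
\item[(D2)] If $V$ has an invariant metric of positive scalar curvature, then $\deg V=1$. Indeed, by the Weitzenb\"ock formula the only zero is the reducible one, and it is nondegenerate.
\end{itemize}
We quote two theorems of Miyazawa.
\begin{itemize}
\item[(M1)] \cite[Theorem 2.12]{m} Suppose that a closed real $4$--manifold $V$ is cut into two connected invariant pieces by a connected $3$--manifold $Y$. Suppose that $H^1(\cdot)^-$ vanishes for $V$, for $Y$ and for both pieces. Then the real Bauer--Furuta invariant of $V$ is obtained from the relative invariants of the pieces by the duality pairing between the real Floer spectra of $Y$ and $-Y$.
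\item[(M2)] \cite[Section 4]{m} The double cover of $S^4$ branched along the $2$--twist spin of the $(-2,3,7)$ pretzel knot, with its spin structure, has degree $3$.
\end{itemize}
We use (M1) in the following form. The same kind of argument appears in \cite{m,mpt}.

\begin{Lem}\label{swap}
Let $Y$ be $S^1\times S^2$ or $T^3$, with a real structure over the half turn of a circle factor. Let $P,P'$ be real $4$--manifolds with boundary $Y$, and let $R,R'$ be real $4$--manifolds with boundary $-Y$. If the four closed manifolds below are admissible, then
$$\deg(P\cup R)\,\deg(P'\cup R')=\deg(P\cup R')\,\deg(P'\cup R).$$
\end{Lem}

\begin{proof}
We have $H^*(Y)^-=0$, so by Mayer--Vietoris (M1) applies. For the product metric on $S^1\times S^2$, or a flat metric on $T^3$, all solutions are reducible. There is exactly one real solution, since $H^1(Y)^-=0$.

Its Dirac operator is invertible. On $S^1\times S^2$ this follows from positive scalar curvature. On $T^3$ a nonzero kernel would be the space $\mathbf C^2$ of parallel spinors. The real structure would then be an antilinear involution of $\mathbf C^2$ commuting with Clifford multiplication, which is impossible because this representation is quaternionic.

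So the real Floer spectrum of $Y$ is a sphere. The four relative invariants lie in stable homotopy groups of spheres, and the pairing is their product. Each of the four products is a nonzero element of the $0$--stem by (D1). Since the negative stems vanish, all four relative invariants are integers, and the formula follows.
\end{proof}

A \emph{circle sum} of two oriented $4$--manifolds is formed by removing a copy of $S^1\times B^3$ from each and gluing the boundaries. Let $V_1,V_2$ be real. In each quotient $V_i/\iota$ choose a circle, away from the branch set, whose preimage is connected. The circle sum of the quotients is double covered by a manifold that we denote $V_1\#_{S^1}V_2$. The twisted $H^2$ of $S^1\times S^2$ vanishes, so real structures can be glued along the neck. For the same reason, a real structure on the sum induces one on each $V_i$.

\begin{Cor}\label{sum}
If two of $V_1$, $V_2$ and $V_1\#_{S^1}V_2$ are admissible, so is the third, and
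$$\deg(V_1\#_{S^1}V_2)=\deg V_1\cdot\deg V_2 .$$
\end{Cor}

\begin{proof}
The dimensions of $H^1(\cdot)^-$ and $H^+(\cdot)^-$ and the number $c_1^2-\sigma$ are additive. Apply Lemma~\ref{swap} with $P'$ and $R'$ the two removed neighborhoods. Their union double covers $S^1\times S^3$, so it has degree $1$ by (D2).
\end{proof}

\section{A pretzel knot appears}

In this section and the next, $\ell$ is odd. Let $\wt M\to M(\ell)$ and $\wt N\to N$ be the $4$--fold covers given by $\langle t^2,x^2\rangle$. Their common boundary is $T^3=\R^3/\Z^3$, with coordinate circles $\mu=t^2$, $y=x^2$ and $\lambda=\partial T_0$. The deck group $\{1,t,x,tx\}$ acts on it by
$$t(u,v,w)=(u+\tfrac12,-v,-w),\qquad x(u,v,w)=(u,v+\tfrac12,w).$$
The monodromy along $y$ is a power of the boundary twist. So $\wt M$ is the product of the figure eight knot exterior with a circle, and the equivariant map $\wt M\to\wt N$ is a homology isomorphism.

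A spin structure on $T^3$ is described by a homomorphism $\varepsilon\colon\Z^3\to\Z/2$. In the constant frame, its spinors satisfy $\psi(p+c)=(-1)^{\varepsilon(c)}\psi(p)$. It extends over the filling $T^2\times D^2$ with meridian $c$ exactly when $\varepsilon(c)=1$, and the extension is unique. We fix the spin structure
\begin{equation}\label{eps}
\varepsilon(\mu)=0,\qquad\varepsilon(y)=1,\qquad\varepsilon(\lambda)=1 .
\end{equation}

\begin{Lem}\label{spin}
The spin structure \eqref{eps} extends uniquely over $\wt M$ and over $\wt N$. All three involutions $t$, $x$, $tx$ preserve the extensions and are odd.
\end{Lem}

\begin{proof}
$\wt M$ has four spin structures, and their restrictions to $T^3$ are distinct. Each has $\varepsilon(\lambda)=1$, because $\lambda$ bounds a fiber. So \eqref{eps} occurs exactly once. The same argument applies to $\wt N$. The deck group preserves \eqref{eps}, hence also the extensions.

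Oddness can be checked on the boundary. The square of a lift of $x$ is translation by $y$, which acts as $(-1)^{\varepsilon(y)}=-1$. The maps $t$ and $tx$ are screw motions with angle $\pi$. The square of a lift of either is translation by $\mu$ followed by a rotation of the frame through $2\pi$. This acts as $-(-1)^{\varepsilon(\mu)}=-1$.
\end{proof}

Let $\Sigma$ be the double cover of $S^3$ branched along the $(-2,3,7)$ pretzel knot. It is the Brieskorn homology sphere $\Sigma(2,3,7)$. Let $Z$ be the mapping torus of its covering involution, and let $\wh Z=\Sigma\times S^1$ be the double cover of $Z$. The twisted $H^2$ of $Z$ vanishes. So $\wh Z$ has exactly one real structure, the one given by the spin structure that does not descend. It is admissible.

By Zeeman's theorem \cite{z}, $Z$ is the result of surgery on the $2$--knot in (M2). Apply Lemma~\ref{swap} along $S^1\times S^2$, comparing with the surgery on the unknotted sphere. By (M2) and (D2) we get
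\begin{equation}\label{three3}
\deg\wh Z=3 .
\end{equation}
This is also a case of \cite[Proposition 7.3]{mpt}. The orientation of $Z$ plays no role, because the mapping torus of an involution has an orientation reversing diffeomorphism.

\begin{Lem}\label{pretzel}
Orient $\lambda$ suitably. Then filling the boundary of $\wt M/x$ by $T^2\times D^2$, with meridian $m=\mu+y+(1-\ell)\lambda$, gives $Z$. The same filling of $\wt N/x$ gives $S^1\times S^3$.
\end{Lem}

\begin{proof}
The classes $m,x,\lambda$ form a basis for the first homology of $T^3/x$. This proves the second statement.

The manifold $\wt M/x$ is a $T_0$--bundle over the torus with basis $t^2x^2$, $x$. Along $t^2x^2$ the monodromy is $a^2\Delta^{2\ell}$. If we trivialize the boundary by the section $m$ instead of $\mu+y$, it becomes $\beta=a^2\Delta^2$. This braid has exponent sum $12$ and trace $3$. So does $\sigma_1^7\sigma_2\sigma_1^3\sigma_2$, whose matrix is
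$$\begin{pmatrix}-6&7\\-1&1\end{pmatrix}\begin{pmatrix}-2&3\\-1&1\end{pmatrix}=\begin{pmatrix}5&-11\\1&-2\end{pmatrix}.$$
Hence the two braids are conjugate. The closure of the second is the $(-2,3,7)$ pretzel knot.

Represent $\beta$ by the lift of the braid to the branched double cover $T_0$ of the disk. It then commutes with the hyperelliptic involution $\eta$. The open book with monodromy $\beta$ is $\Sigma$, the meridian of its binding is $m$, and the covering involution of $\Sigma$ acts by $\eta$ on each page.

The monodromy $\Delta^\ell$ along $x$ is freely isotopic to $\eta$, since $\ell$ is odd. So $\wt M/x$ is the mapping torus of the covering involution on the exterior of the binding. Filling along $m$ puts the binding back.
\end{proof}

\begin{Prop}\label{factor}
Let $R$ be a connected spin filling of $(T^3,\varepsilon)$ over which $x$ extends as an odd involution. If $(\wt N\cup R,x)$ is admissible, then so is $(\wt M\cup R,x)$, and
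$$\deg(\wt M\cup R,x)=3\deg(\wt N\cup R,x).$$
\end{Prop}

\begin{proof}
Admissibility follows from the homology isomorphism $\wt M\to\wt N$. Let $R'$ be the double cover of the filling in Lemma~\ref{pretzel}. Since $\ell$ is odd, $\varepsilon(m)=1$, so the spin structure extends over $R'$. Now $\wt M\cup R'=\wh Z$ has degree $3$, and $\wt N\cup R'$ has degree $1$ by (D2). Apply Lemma~\ref{swap}.
\end{proof}

Let $\overline H$ be the closed manifold obtained from $H$ by gluing its two ends by the identity of $Q$.

\begin{Cor}\label{first}
$\overline H$ has no metric of positive scalar curvature. The double cover of $H$ given by $\langle t^2,x\rangle$ is not a product.
\end{Cor}

\begin{proof}
The $4$--fold cover of $Q$ is $\RP^3$. In it $K$ lifts to a Heegaard torus, with meridians $\mu+y$ and $\mu-y$. The two spin structures of $\RP^3$ therefore induce on $\partial\wt N$ the two structures with $\varepsilon(\lambda)=\varepsilon(\mu+y)=1$. One of them is \eqref{eps}.

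Take $R=\RP^3\times S^1-\operatorname{int}\wt N$. By Proposition~\ref{factor} and (D2), $\deg(\wt M\cup R,x)=3$. So $(\wt M\cup R)/x$ has no metric of positive scalar curvature. This manifold double covers $\overline H$. It is obtained by gluing the ends of the given double cover of $H$, which by (S1) cannot be a product.
\end{proof}

\section{Three involutions and a congruence}

For any $k$, the boundary of $M(k)$ is fibered by $x$--circles over a Klein bottle. Let $X(k)$ be the closed manifold obtained by attaching the associated disk bundle to $M(k)$. It fibers over the base circle of $K$. Let $\wh X(k)\to X(k)$ be the double cover pulled back from that circle.

\begin{Lem}\label{sign}
As an unoriented manifold with a double cover, $X(k)$ does not depend on the choice of $a$.
\end{Lem}

\begin{proof}
Any two lifts of $A$, or any two lifts of $-A$, are conjugate by a power of $\Delta$. Also $-A=PA^{-1}P^{-1}$ for $P=\left(\begin{smallmatrix}0&-1\\1&0\end{smallmatrix}\right)$. So any two choices of $a$ are related by conjugation in $B_3$, which fixes $\Delta^k$, and possibly by inversion. Inversion is realized by reflecting the base circle of $K$, and this preserves the fibration by $x$--circles.
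\end{proof}

\begin{Prop}\label{congruence}
Let $V$ be a closed spin $4$--manifold with the rational homology of $S^1\times S^3$. Suppose that $\Z/2\times\Z/2$ acts on $V$, trivially on rational cohomology, and that its three involutions preserve the spin structure and are odd. For each involution $g$, choose the sign in $d_g=\pm\deg(V,g)$ so that $d_g\equiv1\pmod4$. Then
$$\sum_g d_g\equiv3\pmod 8 .$$
\end{Prop}

Kang, Park and Taniguchi \cite{kpt} found a related phenomenon for covering involutions of $2$--knots: $(\deg^2-1)/8$ modulo $2$ is the value of a homomorphism on the mapping class group. Our proof uses only the classical Burnside congruence \cite{td}. It says that if a finite group $W$ acts on a representation sphere and $f$ is a based equivariant self-map, then the degrees on the fixed sets satisfy
\begin{equation}\label{burnside}
\sum_{w\in W}\operatorname{degree}(f^w)\equiv0\pmod{|W|}.
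\end{equation}

\begin{proof}
The lifts of the action to the spinor bundles form a copy of $\Qe$, whose central element acts as $-1$. Choose an invariant metric. Consider the Seiberg--Witten map based at the spin connection, on coexact imaginary $1$--forms and positive spinors \cite{f,bf}. It is equivariant for $\Gamma=\Qe\times\Pin(2)$, where $\Pin(2)=U(1)\cup\mathbf jU(1)$.

On forms its linear part is $d^+$, which is an isomorphism because $b_2(V)=0$. The kernel and cokernel of the Dirac operator have the same dimension, because $\sigma(V)=0$. Both are sums of copies of the unique irreducible representation of $\Qe$ on which the center acts nontrivially. So they are isomorphic as quaternionic representations of $\Qe$, and hence as representations of $\Gamma$.

A finite dimensional approximation can therefore be regarded as a $\Gamma$--equivariant self-map $f$ of a representation sphere which is the identity where the spinor vanishes. For a subgroup $C\subset\Gamma$, let $d(C)$ be the degree of $f$ on the fixed sphere of $C$. It depends only on the conjugacy class of $C$, and $d(C)=1$ if $(1,-1)\in C$.

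Denote a lift of $g$ to $\Qe$ also by $g$, and put $C_g=\langle(g,\mathbf j)\rangle$. The configurations fixed by $C_g$ are the real configurations of $(V,g)$. Here we use $H^1(V)^-=0$. So $d(C_g)=\pm\deg(V,g)$.

Next consider the embeddings $\Qe\to\Pin(2)$ that take $g$ into $U(1)$. They are all conjugate in $\Pin(2)$. Let $D_g$ be the value of $d$ on the graph of such an embedding. It is odd, by \eqref{burnside} for the group generated by $(1,-1)$.

Let $g,g',g''$ be the three involutions. The elements $(g,1)$, $(1,\mathbf j)$ and $(g',\mathbf i)$ generate a group of order $32$ that normalizes $C_g$. The quotient $W$ has order $8$ and acts on the fixed sphere of $C_g$. Its elements are represented by
$$(1,1);\qquad(1,-1),\ (1,\pm\mathbf j);\qquad(g',\pm\mathbf i);\qquad(g',\pm\mathbf k).$$
Together with $C_g$, an element of the second kind generates a group containing $(1,-1)$. One of the third kind generates the graph of an embedding that takes $g'$ into $U(1)$. One of the fourth kind generates the graph of an embedding that takes $g''$ into $U(1)$. So \eqref{burnside} reads
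$$d(C_g)+3+2D_{g'}+2D_{g''}\equiv0\pmod8 .$$
Since the $D$'s are odd, $d(C_g)\equiv1\pmod4$, and so $d(C_g)=d_g$. Adding the three congruences gives $\sum d_g+9+4\sum D_g\equiv0\pmod 8$. As $\sum D_g$ is odd, the result follows.
\end{proof}

\begin{Cor}\label{five}
Let $\ell$ be odd. For one of its two orientations, $\wh X(2\ell)$ has an admissible real structure of degree $\equiv\pm3\pmod8$.
\end{Cor}

\begin{proof}
Let $R=T^2\times D^2$ be the filling of $T^3$ with meridian $y$, and let $V=\wt M\cup R$. The spin structure extends, since $\varepsilon(y)=1$. The deck group extends linearly over the disks, and its three involutions are odd by Lemma~\ref{spin}.

We have $\wt N\cup R=S^1\times S^3$, where $S^1$ is the $\mu$--circle. So $V$ is a homology $S^1\times S^3$, and the group acts trivially on its cohomology. The involution $x$ acts on $S^1\times S^3$ by a rotation of $S^3$. By Proposition~\ref{factor} and (D2), $\deg(V,x)=3$, that is $d_x=-3$.

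Proposition~\ref{congruence} now gives $d_t+d_{tx}\equiv6\pmod8$. So one of $d_t$, $d_{tx}$ is $5$ modulo $8$. The involutions $t$ and $tx$ are free. Their quotients are the manifolds $X(2\ell)$ built from $a$ and from $a\Delta^\ell$, and Lemma~\ref{sign} completes the proof.
\end{proof}

\section{Capping one end of $H(n,k)$}

\begin{Lem}\label{cap}
Attach $B(n)$ to either end of $H(n,k)$ by the identity of $Q(n)$. The result is a circle sum of $B(n)$ and $X(k)$, along circles that have connected preimages in the double covers.
\end{Lem}

\begin{proof}
Identify $B(n)\cup(Q(n)\times I)$ with the unit disk bundle over $\RP^2$. Let $\mathcal M\subset\RP^2$ be a M\"obius band around the projective line. We may take $N$ to be the part of the bundle over $\mathcal M$ with radius in $[\frac13,\frac23]$. Let $D$ be the part over $\mathcal M$ with radius at most $\frac13$. Then $N\cup D\cong S^1\times B^3$ is a tubular neighborhood of the projective line. The capped cobordism is obtained by replacing it with $M(k)\cup D$.

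Now $\partial N$ is a circle bundle over the Klein bottle $\partial(\mathcal M\times[\frac13,\frac23])$, and $D$ fills the circles over $\mathcal M\times\{\frac13\}$. To get $X(k)$ from $M(k)\cup D$ we must add the disk bundle over the complementary M\"obius band. This is another $S^1\times B^3$, and its core goes once around the base circle of $K$.
\end{proof}

The point is that $X(k)$ does not depend on $n$.

\begin{Prop}\label{obstruction}
If $H(n,k)$ is diffeomorphic to $Q(n)\times I$, then every admissible real structure on $\wh X(k)$, with either orientation, has degree $1$.
\end{Prop}

\begin{proof}
We first put the double cover of $B(n)$ into a closed real manifold $V_n$. Let $V_1=S^2\times S^2$, with the odd involution that exchanges the factors. The antidiagonal is an invariant sphere of square $-2$, and the involution acts freely on it.

Blow up $n-1$ pairs of points of this sphere equivariantly, to get $V_n$. Give one $\overline{\mathbf{CP}}{}^2$ in each pair a spin$^c$ structure with $c_1^2=-1$, and give its partner the conjugate structure. Then $V_n$ is real and $c_1^2=\sigma$. It is simply connected and its $H^+$ is spanned by the invariant diagonal class, so it is admissible. It has an invariant metric of positive scalar curvature \cite{gl}. The proper transform of the antidiagonal has square $-2n$. A neighborhood of its image in $V_n/\iota$ is therefore $B(n)$, with one of its two orientations.

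Orient $X(k)$ in either way. This orients $M(k)$ and $H(n,k)$. The caps at the two ends of $H(n,k)$ inherit opposite orientations. Choose the end whose cap is oriented like $B(n)\subset V_n/\iota$, and replace this $B(n)$ by $B(n)\cup H(n,k)$. By Lemma~\ref{cap}, this changes $V_n$ into $V_n\#_{S^1}\wh X(k)$.

Suppose that $H(n,k)$ is a product. Choose a product structure that is the identity on the capped end. On the other end it is a diffeomorphism of $Q(n)$. This diffeomorphism induces an inner automorphism of $\pi_1$, because the map $H(n,k)\to Q(n)\times I$ is the identity on both ends. By (S2) it is isotopic to the identity. So $B(n)\cup H(n,k)\cong B(n)$ relative to the boundary, and $V_n\#_{S^1}\wh X(k)$ is equivariantly diffeomorphic to $V_n$. By (D2) and Corollary~\ref{sum},
$$1=\deg\bigl(V_n\#_{S^1}\wh X(k)\bigr)=\deg V_n\cdot\deg\wh X(k).\qedhere$$
\end{proof}

Combining this with Corollary~\ref{five} gives:

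\begin{Cor}\label{twomodfour}
If $k\equiv2\pmod4$, then $H(n,k)$ is not a product for any $n\ge1$.\qed
\end{Cor}

\begin{proof}[Proof of Theorems~\ref{one} and~\ref{two}]
We have $H_r=H(2^r,\ell)$ with $\ell$ odd. By Lemma~\ref{covers}, two of its double covers have the form $H(2^{r-1},2\ell)$. By Corollary~\ref{twomodfour} neither is a product. Hence $H_r$ is not a product. For $r=1$ the third double cover is not a product by Corollary~\ref{first}.
\end{proof}

\section{Other spherical $3$--manifolds}

Take $\ell=1$ in Lemma~\ref{pretzel}, and let $\gamma\subset Z$ be the loop $x$ on the boundary of $\wt M/x$. It is a section of the fibration $Z\to S^1$. Its useful property is the following.

\begin{Lem}\label{group}
The quotient of $\pi_1(Z)$ by the relation $\gamma^4=1$ is cyclic of order $4$, generated by $\gamma$.
\end{Lem}

\begin{proof}
The group $\pi_1(Z)$ is generated by $F=\pi_1(T_0)$, $\mu$ and $x$. The elements $\mu$ and $x$ act on $F$ by $a^2$ and $\Delta$, and $\mu x^2=1$. If $x^4=1$ then $\mu^2=1$. So the image of $F$ is a quotient of the fundamental group of the open book with monodromy $a^4$. That open book is the double branched cover of the figure eight knot, whose fundamental group is $\Z/5$.

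Hence the image of $F$ is abelian. The relation $\mu x^2=1$ makes it a quotient of the cokernel of $A^2-\mathrm{Id}$, which is trivial. So $\gamma$ generates the quotient. It has order $4$ there, because it generates $H_1(Z)=\Z$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{three}]
The Sylow $2$--subgroup of $\pi=\pi_1(S)$ is cyclic or generalized quaternion, so $\pi$ has an element $c$ of order $4$. Choose $p$ disjoint circles in the interior of $S\times I$ that represent $c$. Let $E_p$ be the result of taking a circle sum with $(Z,\gamma)$ along each of them. Let $\overline E_p$ be obtained by gluing the ends of $E_p$ by the identity.

\emph{The homeomorphism type.} The exterior of $\gamma$ in $Z$ fibers over the circle with acyclic fiber. So it has a map to $S^1\times B^3$ which is a diffeomorphism on the boundary and a homology equivalence over the group ring $\Z[\Z]$. This is a degree one normal map, because $Z$ is spin and has signature zero.

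We obtain a map $E_p\to S\times I$. It is an isomorphism on $\pi_1$ by Lemma~\ref{group} and van Kampen's theorem. So it is a homotopy equivalence, and it is simple because $\mathrm{Wh}(\Z)=0$.

Topological normal invariants of $S^1\times B^3$ relative to the boundary are detected by the signature. So our map is normally cobordant to the identity, by a cobordism supported over the $p$ copies of $S^1\times B^3$. The surgery obstruction of this cobordism lies in the image of
$$L_5^s(\Z[\Z])\to L^s_5(\Z[\Z/4])\to L_5^s(\Z[\pi]),$$
and the middle group is zero \cite{w}. Therefore $E_p$ is topologically $s$--cobordant to $S\times I$ relative to the boundary. As $\pi$ is finite, the two are homeomorphic relative to the boundary \cite{fq}. Hence $\overline E_p$ is homeomorphic to $S\times S^1$.

\emph{The diffeomorphism type.} The cover of $\overline E_p$ given by $\langle c\rangle\times\Z$ is homeomorphic to $L(4,1)\times S^1$. Let $V$ be its double cover given by $\langle c^2\rangle\times\Z$. The deck involution preserves all spin structures of $V$, and those that do not descend make $V$ an admissible real manifold.

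Each of the $p$ circles has a lift to $S^3/\langle c\rangle\times S^1$ that covers it once and represents $c$. The preimage of this lift in $S^3/\langle c^2\rangle\times S^1$ is connected. So
$$V=V'\#_{S^1}\wh Z\#_{S^1}\cdots\#_{S^1}\wh Z\qquad(p\text{ copies of }\wh Z),$$
where $V'$ includes the circle sums along all the other lifts. By Corollary~\ref{sum}, \eqref{three3} and (D1), $\deg V=3^p\deg V'\ge3^p$.

A closed manifold has finitely many covers of a given degree, and each has finitely many spin structures. So it gives rise to only finitely many such degrees, and the $\overline E_p$ fall into infinitely many diffeomorphism types. By (S1), gluing the ends of one cobordism yields only finitely many closed manifolds. So the $E_p$ also fall into infinitely many diffeomorphism types.
\end{proof}

\section{More on the covers of $H$}

\begin{Rm}
In the notation of \cite{a}, $B(2)$ is the rational ball $W$. The fiber of $X(\pm1)\to S^1$ is the open book with monodromy $\Delta^{\pm1}$. This is the $3$--fold branched cover of the trefoil, namely $Q$. So for $\ell=\pm1$, Lemma~\ref{cap} agrees with Akbulut's discovery that a capped copy $W_+$ of $H$ is built from a $2$--knot fibered by punctured copies of $Q$, the $3$--twist spun trefoil. Since $X(\pm1)$ has positive scalar curvature, Proposition~\ref{obstruction} gives nothing when applied to $H(2,\pm1)$ itself. This is why we passed to double covers. Our results do not decide whether $W_+$ is diffeomorphic to $W$.
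\end{Rm}

\begin{Rm}\label{last}
Let $H'$ be obtained from $Q\times I$ by replacing a neighborhood of a loop of order $4$ with the exterior of the $3$--twist spun trefoil, as in \cite[Section 11]{a}. Any gluing of the ends of $H'$ is a circle sum of two mapping tori of $Q$. A circle sum is a connected sum followed by surgery on a circle, so this manifold has positive scalar curvature by (S1) and \cite{gl}. By Corollary~\ref{first}, $H$ is not diffeomorphic to $H'$.

The proof of \cite[Theorem 1]{a} describes the $8$--fold cover by lifting such a loop to $S^3$. As far as we can tell, it therefore computes the cover of $H'$, and a further argument is needed for $H$. We have not found one. Nothing above depends on that theorem or contradicts its statement. Granting the statement, $H$ and its three double covers are counterexamples to \cite[Conjecture 1.1]{c}.
\end{Rm}

\end{document}
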